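\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{problem}[lemma]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Robust mixing is typical on symplectic laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study normally hyperbolic laminations of symplectic diffeomorphisms, with compact connected leaves, over a mixing hyperbolic basic set. For each $r=1,2,\dots,\infty$ we show that the entire lamination is topologically mixing for a $C^r$ dense set of symplectic maps, and remains so under all $C^1$ small perturbations. The leaves may have any dimension and carry any dominated dynamics. Neither a bunching condition nor closeness to a product is required. We also show that the natural invariant measures on the lamination are $C^r$ generically mixing. The proofs use random perturbations on many scales, which produce ergodic iterated function systems and symplectic blenders.
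\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

For many smooth symplectic maps, invariant tori fill a set of positive measure, and the motion between them is poorly understood. In Arnold's mechanism of instability \cite{A}, orbits travel along a normally hyperbolic manifold by making repeated homoclinic excursions. These excursions generate a normally hyperbolic lamination, whose simplest model is the product of a horseshoe $\Lambda$ with a compact symplectic manifold $N$. \emph{Is the typical dynamics on such a lamination robustly transitive?}

Nassiri and Pujals \cite{NP} introduced symplectic blenders, after Bonatti and D\'iaz \cite{BD}, to attack this question. Their Theorem A concerns a partially hyperbolic product $f_1\times f_2$ in which $f_2$ has a weakly hyperbolic periodic point. It gives an open set of symplectic maps, accumulating on the product, with a mixing set that is Hausdorff close to $\Lambda\times N$. They obtain the whole continuation of $\Lambda\times N$ when $f_2$ is integrable.

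Further examples are due to Barrientos and Raibekas \cite{BR}. For two-dimensional leaves, new blenders were built by Guardia and Paradela \cite{GP} and by Li and Turaev (see the account in \cite{P1}). The results closest to ours are those of Paradela. In \cite{P1} he assumes that $f_2$ has a non-degenerate elliptic fixed point, together with domination and pinching conditions whose strength depends on $\dim N$. He obtains mixing laminations for small real-analytic unfoldings of $f_1\times f_2$, in an open and dense set of directions. In \cite{P2} he shows, when $N$ is a surface, that the natural measures are ergodic for almost every small value of the unfolding parameter.

When $\Lambda$ is a manifold one can use accessibility. See Horita and Sambarino \cite{HS} and Leguil and Zhang \cite{LZ}; the $C^r$ density of stable accessibility has been announced by Feng and Zhu, as reported in \cite{Di}. Over a Cantor set there are no continuous families of $su$-loops, and these methods do not apply. Related genericity results concern drift along cylinders \cite{GT} and transitivity of iterated function systems \cite{KN,Zh}.

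Here we answer the question in every $C^r$ topology, with no hypothesis on the dynamics along the leaves.

\subsection{Preliminaries and definitions}
Let $(X,\omega)$ be a symplectic manifold of dimension $2d$, with a compatible Riemannian metric. We write $\Diff^r_\omega(X)$ for the space of $C^r$ symplectic diffeomorphisms, and ``smooth'' means $C^\infty$. Smooth maps are dense in $\Diff^r_\omega(X)$, by Zehnder \cite{Z2}. If $X$ is not compact we use the Whitney topology. All our conditions concern a compact subset of $X$, so the results hold for the uniform topology as well.

As in \cite{NP}, partial hyperbolicity means that the growth rates on $E^s$, $E^c$ and $E^u$ are separated by constants independent of the point. The strong leaves are denoted by $W^{ss}$ and $W^{uu}$.

Let $f:\Lambda\to\Lambda$ be a topologically mixing, locally maximal hyperbolic set with more than one point. Let $N$ be a closed connected manifold of dimension $2n\ge2$.

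\begin{definition}
An open set $\cN\subset\Diff^1(X)$ is a \emph{fibered family} if there is a relatively compact open set $V\subset X$ such that every $G\in\cN$ has the following properties.
\begin{enumerate}
\item The set $\Gamma_G=\bigcap_{t\in\mathbb Z}G^t(\overline V)$ lies in $V$ and is partially hyperbolic, with $\dim E^s=\dim E^u$.
\item There is a homeomorphism $\Lambda\times N\to\Gamma_G$, continuous in $G$, which sends $\{x\}\times N$ onto a $C^1$ submanifold $N_x$ with $TN_x=E^c$, and $G(N_x)=N_{f(x)}$.
\item If $y\in W^s(x)$, sliding along strong stable leaves defines a homeomorphism $N_x\to N_y$, the \emph{stable holonomy}. It is continuous in $(x,y,G)$ for $y\in W^s_{loc}(x)$. The same holds for unstable leaves.
\end{enumerate}
We put $\cN^r_\omega=\cN\cap\Diff^r_\omega(X)$.
\end{definition}

\subsection{Robustly mixing laminations}

\begin{maintheorem}\label{A}
Every fibered family $\cN$ contains a $C^1$ open set $\cU$ such that $\cU\cap\cN^r_\omega$ is $C^r$ dense in $\cN^r_\omega$ for all $1\le r\le\infty$, and for every $G\in\cU$:
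\begin{enumerate}
\item there is a hyperbolic periodic point $P\in\Gamma_G$ such that $W^s(P)\cap\Gamma_G$ and $W^u(P)\cap\Gamma_G$ are dense in $\Gamma_G$;
\item $G:\Gamma_G\to\Gamma_G$ is topologically mixing.
\end{enumerate}
Moreover, for $G$ in a residual subset of $\cN^r_\omega$, the set $\Gamma_G$ is contained in a homoclinic class.
\end{maintheorem}

The maps in $\cU$ need not be symplectic. By \cite{HPS} (see also \cite[\S4.1]{NP}), a small $C^1$ neighborhood of a dominated product is a fibered family. This gives the following statement.

\begin{maincorollary}\label{B}
Let $f_1\in\Diff^r_\omega(M)$ have a non-trivial, mixing, locally maximal hyperbolic set $\Lambda$. Let $N$ be closed and connected, and let $f_2\in\Diff^r_\omega(N)$ be dominated by $f_1|_\Lambda$, that is, $\Lambda\times N$ is partially hyperbolic for $f_1\times f_2$ with center $TN$. Then the whole continuation of $\Lambda\times N$ is $C^1$ robustly topologically mixing for an open and dense set of maps in a neighborhood of $f_1\times f_2$ in $\Diff^r_\omega(M\times N)$.
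\end{maincorollary}

In comparison with \cite[Theorem A]{NP}, the weakly hyperbolic point is no longer assumed, the mixing set is the entire continuation, and the open set is dense near the product. We do not assert, as is done there, that the open set is connected. Our theorems do not cover the real-analytic topology of \cite{P1,P2}.

\subsection{Ergodicity of the natural measures}
If $G$ is symplectic, so is each leaf $N_x$. Let $m_x$ be its normalized symplectic volume. Let $\nu$ be the equilibrium state of a H\"older potential on $\Lambda$, for instance a fully supported Bernoulli measure on a horseshoe. Then $\rho_{G,\nu}=\int m_x\,d\nu(x)$ is invariant, and its support is $\Gamma_G$.

\begin{maintheorem}\label{C}
Let $1\le r\le\infty$. For every $G$ in a residual subset of $\cN^r_\omega$, all the measures $\rho_{G,\nu}$ are mixing.
\end{maintheorem}

This answers the question on ergodicity in \cite[Problem 6.3]{NP}, in every dimension. We do not prove stable ergodicity.

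\subsection{Iterated function systems}
Loops of holonomies define volume preserving homeomorphisms of a periodic leaf. These are the scattering maps of \cite{DLS}; without bunching they are only H\"older. A horseshoe offers $2^k$ loops which can be perturbed independently, by amounts exponentially small in $k$. We perturb them at random. As in the Alon--Roichman theorem \cite{AR}, the number of random generators needed to control a space of functions is only logarithmic in its dimension. This yields ergodicity. Random perturbations on many scales are also used by Tang and Li \cite{TL}, in the $C^1$ conservative setting.

\subsection{Blenders and a heuristic model}
We create a blender from an arbitrary hyperbolic periodic point $P$. The aim is that every strong unstable plaque near $P$ contains a point which returns near $P$ with hyperbolic derivative. This is a form of the recurrent compact set criterion of Moreira and Yoccoz \cite{MY}, and we verify it by their probabilistic method. The method was applied to blenders in \cite{MS} and, in the $C^1$ topology, in \cite{ACW}. Compare also property SH of Pujals and Sambarino \cite{PS}.

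Heuristically, a symplectic matrix never strongly contracts a Lagrangian plane in general position. So the plaque may wander along the leaves for a long time, provided that it is twisted at random at short intervals, and all the expansion is gained in a final stay near $P$. If the wandering lasts for a time of order $K^2$, only $e^{O(K^2)}$ plaques have to be considered. We give each of them $K^3$ independent trials.

\medskip
Section \ref{s2} sets up the perturbations. Section \ref{s3} studies the iterated function systems, and Section \ref{s4} constructs the blenders. The main theorems are proved in Section \ref{s5}, and Section \ref{s6} lists some open problems.

\section{Horseshoes of leaves and their perturbations}\label{s2}

\subsection{Holonomies}
The local strong stable leaves through $N_x$ form a $C^1$ manifold $W^s_{loc}(N_x)$, see \cite{HPS}. Let $\pi:W^s_{loc}(N_x)\to N_x$ be the projection along them. If $G$ is symplectic, then $E^s$ is the kernel of $\omega$ on $E^s\oplus E^c$. Hence $\omega^n$ is a volume form on the $2n$-dimensional discs in $W^s_{loc}(N_x)$ transverse to $E^s$.

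\begin{lemma}\label{vol}
Let $G\in\cN^1_\omega$. On a small $C^1$ disc $T$ of this kind, $\pi$ is a homeomorphism onto an open subset of $N_x$, and it preserves the measure $|\omega^n|$. In particular, stable and unstable holonomies send $m_x$ to $m_y$.
\end{lemma}

\begin{proof}
Injectivity follows from transversality, and openness from invariance of domain. Let $\pi_t$ be the projection onto $N_{f^t(x)}$ along a fixed smooth field of normal discs. The maps $h_t=G^{-t}\pi_tG^t|_T$ converge uniformly to $\pi|_T$, by domination. The tangent planes of $G^t(T)$ approach $E^c$, so the Jacobian of $h_t$ with respect to $\omega^n$ tends uniformly to $1$. For large $t$, the map $h_t$ has degree one over any given compact subset of the interior of $\pi(T)$. We may therefore pass to the limit in the change of variables formula.
\end{proof}

We will also use the following observation, valid for all $G\in\cN$.
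\begin{itemize}
\item[(S)] Suppose that $y\in\Gamma_G$ is a limit of points of $W^s(P)$ whose forward orbits stay in a small fixed neighborhood of $\Gamma_G$. Then $y$ is a limit of points of $W^s(P)\cap\Gamma_G$.
\end{itemize}
Indeed, slide these points along their local strong stable discs until they reach $W^u_{loc}(N_x)$, where $y\in N_x$. The full orbits of the resulting points stay in $V$.

\subsection{Admissible discs}\label{horse}
Let $G\in\cN^\infty_\omega$, let $p=p_0\in\Lambda$ be periodic, and put $N_0=N_p$. For $Y\subset N_0$ we write $|Y|=m_p(Y)$. Choose $p_1,\dots,p_7\in W^s(p)\cap W^u(p)\cap\Lambda$ on distinct non-periodic orbits. Take $0<\eps\ll\eps_0\ll1$, and let $V_a$ be the $\eps_0$-neighborhood of $N_{p_a}$.

For a large multiple $q$ of the period of $p$, let $g$ be the Birkhoff--Smale return map. It is the restriction of $G^q$ to $64$ branches. The branch $(a,b)$ consists of the points of $V_a$ that follow the forward orbit of $N_{p_a}$, then the backward orbit of $N_{p_b}$, and arrive in $V_b$. Intermediate iterates stay away from $V_1,\dots,V_7$. So if $\Phi$ is supported near these seven sets, the return map of $\Phi\circ G$ is $\Phi\circ g$.

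Fix a finite $r\ge2$ and write $\ell_z=W^{uu}_\eps(z)$. An \emph{admissible disc} in $V_a$ is a disc $C^1$ close to some $\ell_z$, $z\in N_{p_a}$, whose derivatives up to order $r$ obey fixed bounds. The bounds are chosen to be preserved by the graph transform and to hold for all strong unstable plaques. The following facts are standard \cite{HPS,PSW}. They hold uniformly for $g$ and its $C^r$ small perturbations.

\begin{itemize}
\item[(H1)] The image of an admissible disc under each branch contains an admissible disc.
\item[(H2)] The points with forward itinerary $\xi=\xi_0\xi_1\dots$ form a $C^1$ manifold $W(\xi)$ of dimension $d'=2d-\dim E^u$, a piece of the local stable manifold of a leaf. It meets each admissible disc in $V_{\xi_0}$ once, uniformly transversally and away from the boundaries. The tangent planes of the $W(\xi)$ have a common modulus of continuity.
\item[(H3)] There are $1<\chi<\mu$ such that, up to a constant factor, $t$ iterates expand admissible discs by at least $\mu^t$, expand the $W(\xi)$ by at most $\chi^t$, and contract strong stable leaves by at least $\mu^{-t}$. The projection $\pi:W(0^\infty)\to N_0$ is H\"older.
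\end{itemize}

Let $L\geq2$ be a Lipschitz constant for the return maps, their inverses and their derivatives. The rates $L,\mu,\chi$, and the numbers $\lambda,\theta\in(0,1)$ below, are valid on a $C^2$ neighborhood of $g$. \emph{They do not depend on $r$.} The letters $C,c$ denote positive constants which may depend on $r$ and on the size $\eta$ of the perturbations below. They never depend on words, discs, levels or parameter values.

Let $\ell$ be admissible in $V_0$. For a sequence $\xi=\xi_1\xi_2\dots$ put $z(\ell,\xi)=\ell\cap W(0\xi)$. For a finite word $\xi$, which will always be empty or end in $0$, put $z(\ell,\xi)=z(\ell,\xi0^\infty)$. Let $\ell^\xi$ be the admissible disc in $V_0$ obtained from $\ell$ by following $\xi$. Define
\[
H(\ell)=\pi\bigl(\ell\cap W(0^\infty)\bigr)\in N_0,
\qquad
D(\ell,\ell')=\sup\dist\bigl(z(\ell,\xi),z(\ell',\xi)\bigr).
\]
The supremum is over all sequences $\xi$ and all the perturbations $g_v$ defined in \S\ref{sites}. Note that $H(\ell^\xi)=\pi g_v^{|\xi|}z(\ell,\xi)$.

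\begin{lemma}\label{discs}
There are $\lambda,\theta\in(0,1)$ such that, for admissible $\ell,\ell'$ in $V_0$, $x\in N_0$ and $t\ge1$:
\begin{enumerate}
\item[(a)] $\dist(H(\ell^\xi),H(\ell'^\xi))\le C\bigl(L^{|\xi|}D(\ell,\ell')\bigr)^\theta$;
\item[(b)] $D(\ell^{0^t},\ell_x)\le C\lambda^t+C\dist(H(\ell^{0^t}),x)^\theta$;
\item[(c)] every family of discs of the form $\ell^{0^t}$ has a $C(L\mu^{-r})^t$-dense subset, with respect to $D$, with at most $e^{Ct}$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from (H3).

Suppose that $\ell$ and $\ell'$ meet $W(0^\infty)$ at points a distance $\sigma$ apart. Then $z(\ell,0^i\xi)$ and $z(\ell',0^i\xi)$ are within $\sigma+C\mu^{-i}$ of each other, on the same manifold $W$. Hence
\[
D(\ell^{0^i},\ell'^{0^i})\le C\chi^i(\sigma+\mu^{-i}).
\]
Put $x'=H(\ell^{0^t})$. Apply this inequality first to $\ell^{0^{t-i}}$ and $\ell_{g^{-i}x'}$, with $i=\lfloor t/2\rfloor$. Apply it again to $\ell_{g^{-i}x}$ and $\ell_{g^{-i}x'}$, with $L^i\dist(x,x')\approx\mu^{-i}$. This gives (b).

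The part of $\ell$ that is mapped onto $\ell^{0^t}$ has diameter at most $C\mu^{-t}$. Up to an error $C\mu^{-rt}$, it is determined by its location and a Taylor polynomial of degree $r-1$. There are at most $e^{Ct}$ choices for these data at this precision. Iterating $t$ times gives (c).
\end{proof}

\subsection{Random perturbations}\label{sites}
We call the symbols $3,\dots,7$ \emph{markers}. A \emph{site} of \emph{level} $k\ge0$ is a word $s=aw0$, where $a$ is a marker and $w\in\{1,2\}^k$. Let $R_s\subset V_a$ be the set of points whose $g$-itinerary begins with $s$. No site is a prefix of another. So distinct sites of levels $k,k'$ satisfy $\dist(R_s,R_{s'})\ge cL^{-\min(k,k')}$.

Fix a finite-dimensional Euclidean space of smooth compactly supported Hamiltonians that realizes every $2$-jet at every point of $\overline V$. Let $\varphi_v$ be the time-one map of a Hamiltonian $v$ in this space. For each site $s$ of level $k$ choose a parameter $v_s$ with
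\[
|v_s|\le\alpha_k:=\eta L^{-(r+2)k},
\]
where $\eta>0$ is small. Cut off $v_s$ at a distance of order $L^{-k}$ from $R_s$, so that the supports are disjoint. Let $\Phi_v$ be the time-one map of the sum of these Hamiltonians, and put
\[
G_v=\Phi_v\circ G,\qquad g_v=\Phi_v\circ g.
\]
The map $\Phi_v$ equals $\varphi_{v_s}$ near $R_s$, and it is $O(\eta)$-close to the identity in $C^r$. It is smooth if only finitely many $v_s$ are non-zero. In general it is the $C^r$ limit of its finite truncations.

In each construction we perturb certain sites only. Their parameters are independent and uniformly distributed in the balls $|v_s|\le\alpha_k$, and the other parameters are zero. In the words $\xi$ that we use, every occurrence of a marker being perturbed begins a site. Consequently $z(\ell,\xi)$ and $\ell^\xi$ depend only on the parameters of the sites occurring in $\xi$.

Suppose that a site $s$ of level $k$ occurs exactly once in $\xi$, starting at position $i$. Freeze all the other parameters, and put
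\[
z=g_v^i\,z(\ell,\xi),\qquad y=\varphi_{v_s}^{-1}(z),\qquad B=D\varphi_{v_s}(y).
\]
Then $y$ lies on an admissible disc $\ell'$, and $z$ lies on $W'=W(\xi_i\xi_{i+1}\dots0^\infty)$. Neither $\ell'$ nor $W'$ depends on $v_s$, and $H(\ell^\xi)$ is a fixed function of $z$. Let $z_0=\ell'\cap W'$. We write $\angle(E,F)$ for the least angle between non-zero vectors of two planes.

\begin{lemma}\label{one}
Let $\eta$ be small, let $v_s$ be uniform in the ball of radius $\alpha\le\alpha_k$, and let $Y\subset N_0$ be measurable.
\begin{enumerate}
\item[(a)] The law of $z$ is supported within $C\alpha$ of $z_0$. Its density on $W'$ is at most $C\alpha^{-d'}$, and at least $c\alpha^{-d'}$ within $c\alpha$ of $z_0$.
\item[(b)] $\PP\bigl(H(\ell^\xi)\in Y\bigr)\le C\alpha^{-d'}|Y|$.
\item[(c)] For measurable fields $E$, $F$ of Lagrangian planes along $\ell'$, $W'$, and $\gamma>0$,
\[
\PP\bigl(H(\ell^\xi)\in Y,\ \angle(BE(y),F(z))<\gamma\bigr)\le C\alpha^{-C}\gamma^c|Y|.
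\]
\item[(d)] There is $c_*>0$ with the following property. If $i=1$ and $D(\ell,\tilde\ell)\le c_*\alpha_k$, then the law of $z$ for $\tilde\ell$ and $\alpha=\alpha_k$ is at least $c$ times the law of $z$ for $\ell$ and $\alpha=c_*\alpha_k$.
\end{enumerate}
\end{lemma}

We call the ball of radius $c_*\alpha_k$ the \emph{reduced ball}.

\begin{proof}
Work in a Darboux chart, and let $X_{v_s}$ be the Hamiltonian vector field of $v_s$. At the origin, the derivative of $v_s\mapsto(y,z,B)$ is determined by
\[
\dot z-\dot y=X_{v_s}(z_0),\qquad \dot B=DX_{v_s}(z_0).
\]
It is onto $T\ell'\times TW'\times\mathfrak{sp}(2d)$, with a uniformly bounded right inverse. Append to $(y,z,B)$ the projection of $v_s$ on the kernel of this derivative. By (H2), for small $\eta$, the derivative of the resulting map is close to a constant isomorphism. So the map is uniformly bi-Lipschitz, and its image contains a ball of radius $c\alpha$ about the image of the origin. Fubini's theorem gives (a). It also shows that the joint density of $(y,z,B)$ is at most $C\alpha^{-C}$.

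By Lemma \ref{vol} and Fubini's theorem, the set of $z\in W'$ for which $H(\ell^\xi)\in Y$ has volume at most $C|Y|$. This gives (b).

For fixed $y,z$, the angle condition in (c) implies $|\det(BE,F)|\le C\gamma$, in orthonormal bases of $E$ and $F$. These determinants form a compact family of polynomials in $B$. None vanishes identically on the connected group $\mathrm{Sp}(2d)$, which acts transitively on Lagrangian planes. Their sublevel sets near the identity therefore have measure at most $C\gamma^c$. Integration in $y,z$ gives (c).

In (d), the points $z_0$ of the two discs are within $Lc_*\alpha_k$ of each other. So (d) follows from (a) when $c_*$ is small.
\end{proof}

\section{Iterated function systems}\label{s3}

Fix a horseshoe as in \S\ref{horse}, and a $C^1$ neighborhood of $G$ on which it persists. A property is \emph{typical} if it holds on a countable intersection of $C^1$ open sets of symplectic maps in this neighborhood, each containing a $C^\infty$ dense set of the smooth ones. A typical property is residual there in every $C^r$ topology, including $r=\infty$.

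\subsection{Ergodicity}
We use the fact that the Schatten class $S_p$, $2\le p<\infty$, has type $2$ with constant $O(\sqrt p)$ \cite{T}. Thus independent centered random operators $Z_i$ satisfy
\begin{equation}\label{type}
\EE\Bigl\|\sum Z_i\Bigr\|_p\le C\sqrt p\,\Bigl(\sum\EE\|Z_i\|_p^2\Bigr)^{1/2}.
\end{equation}

\begin{lemma}\label{finite}
Let $S_{k,i}$, for $k\ge1$ and $1\le i\le2^k$, be independent random volume preserving homeomorphisms of $N_0$. Suppose that, for every $x$, the law of $S_{k,i}(x)$ has density at most $e^{Ck}$. Then, almost surely, the functions in $L^2(N_0)$ invariant under all the $S_{k,i}$ form a finite-dimensional space.
\end{lemma}

\begin{proof}
Put $M_k\psi=2^{-k}\sum_i\psi\circ S_{k,i}$ and $\overline M_k=\EE M_k$. The operator $\overline M_k$ has a kernel bounded by $e^{Ck}$. So it is Hilbert--Schmidt, and at most $e^{C'k}$ of its singular values exceed $2^{-k}$. Fix an orthonormal basis of $L^2(N_0)$. Let $\Pi_k$ be the orthogonal projection onto the span of the corresponding left singular vectors and the first $k$ basis vectors. Then $\Pi_k\to I$ strongly, and $\|(I-\Pi_k)\overline M_k\|\le2^{-k}$.

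The operator $(M_k-\overline M_k)\Pi_{k+1}$ is a sum of $2^k$ independent centered terms, each of norm at most $2^{1-k}$ and rank $e^{O(k)}$. By \eqref{type} with $p=k+1$, its expected norm is at most $C\sqrt k\,2^{-k/2}$. Hence the numbers
\[
b_k=\|(I-\Pi_k)M_k\Pi_{k+1}\|
\]
are almost surely summable. If $u$ is invariant and $\|u\|=1$, then
\[
\|\Pi_{k+1}u\|=\|\Pi_{k+1}M_k^*u\|\le\|\Pi_ku\|+b_k.
\]
Thus $\|\Pi_{k_0}u\|\ge1-\sum_{k\ge k_0}b_k$. For large $k_0$, the projection $\Pi_{k_0}$ is injective on the invariant functions.
\end{proof}

For a site $s$ with marker $3$, define $S_s:N_0\to N_0$ by
\[
S_s(x)=g^{-|s|}H(\ell_x^{\,s}).
\]
This is the unstable holonomy to the leaf with itinerary $0^\infty s0^\infty$, followed by the stable holonomy back to $N_0$. It is a volume preserving homeomorphism.

\begin{proposition}\label{erg}
Typically, the group generated by the maps $S_s$ is ergodic on $N_0$.
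\end{proposition}

\begin{proof}
Let $\psi$ range over a countable dense subset of $C(\overline V)$, and let $j\ge1$. Consider the condition that some convex combination of functions $\psi\circ S$, with $S$ in the group, has variance less than $1/j$. Each such condition is $C^1$ open, and together they are equivalent to ergodicity. It suffices to find, for smooth $G$, any $r$ and any small $\eta$, a parameter $v$ for which the group of $G_v$ is ergodic. Each condition then holds for a smooth truncation of $G_v$.

Choose at random the parameters of the sites with marker $3$ and level $k\ge1$. By Lemmas \ref{one}(b) and \ref{finite}, we may fix them so that the common invariant sets of the corresponding maps form a finite algebra, modulo null sets.

Let $Y$ be a non-trivial member of this algebra. The parameters of the remaining site $30$ for which $S_{30}$ preserves $Y$ form a closed set. Suppose that this set contains a ball. With $v_{30}$ uniform in that ball,
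\[
1_Y(x)=\PP(S_{30}(x)\in Y)\quad\text{for almost every }x.
\]
The submersion $v_{30}\mapsto z$ of Lemma \ref{one}, for the disc $\ell_x$, depends continuously on $x$ in the $C^1$ topology. So the law of $z$ is continuous in total variation, and the right side is continuous in $x$. This is impossible, since $N_0$ is connected. Hence some value of $v_{30}$ preserves none of the finitely many sets $Y$.
\end{proof}

\subsection{From almost every disc to every disc}

\begin{proposition}\label{cover}
Typically, the following holds. For every open set $O\subset X$ meeting $N_0$ and every admissible disc $\ell$ in $V_0$, there is a word $\xi$ in the symbols $0,\dots,4$ such that $g^{|\xi|}z(\ell,\xi)\in O$.
\end{proposition}

\begin{proof}
By taking a countable basis, it suffices to treat one set $O$. Call $\ell$ \emph{good} if such a word exists. Goodness is open with respect to $D$, and $\ell$ is good if some $\ell^\xi$ is, with $\xi$ in these symbols. The condition that all $\ell_x$, $x\in N_0$, are good is $C^1$ open by compactness. It implies that all admissible discs are good, by Lemma \ref{discs}(b). We must approximate a smooth $G$ satisfying Proposition \ref{erg} by maps with this property.

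Let $O^*$ be the set of $x\in N_0$ for which $\ell_x$ is good through a word in $0,\dots,3$. It is open and contains $O\cap N_0$. Suppose that $S_s(x)$ lies in $O^*$ and is recurrent for $g|_{N_0}$. By Lemma \ref{discs}(b), the discs $\ell_x^{\,s0^t}$ accumulate on $\ell_{S_s(x)}$, so $x\in O^*$. By Poincar\'e recurrence and ergodicity, $|O^*|=1$.

We now perturb sites with marker $4$, which does not affect $O^*$. Take any $r$ with $(L^5\mu^{-r})^\theta<\lambda^2$, and any small $\eta$. Put $t_k=bk$, where the integer $b$ satisfies $\lambda^{\theta b}<L^{-(r+2)}$. We will choose, in this order, a large $k_0$, a compact set $Y\subset O^*$ of measure close to $1$, and a large $k_1$.

Put $Y_{k_1}=Y$, and define $Y_k$ for $k_0\le k<k_1$ by descending induction. For a site $s$ with marker $4$ and level $k$, let
\[
q_s(x)=\PP\bigl(H(\ell_x^{\,s0^{t_{k+1}}})\in Y_{k+1}\bigr),
\]
with $v_s$ uniform in the reduced ball. Set $Y_k=\{x:\sum_sq_s(x)\ge2^{k/2}\}$. These sets are not random. By Lemma \ref{vol}, $\int q_s=|Y_{k+1}|$. Markov's inequality gives
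\[
|N_0\setminus Y_k|\le(1-2^{-k/2})^{-1}|N_0\setminus Y_{k+1}|,
\]
and therefore $|N_0\setminus Y_{k_0}|\le C|N_0\setminus Y|$.

Let $\cD_k$ be the family of discs of the form $\ell^{0^{t_k}}$ whose image under $H$ is within $\lambda^{t_k}$ of $Y_k$. For $k\ge k_0$, each of them is within $c_*\alpha_k$ of some $\ell_x$ with $x\in Y_k$, by Lemma \ref{discs}(b). Fix $\tilde\ell\in\cD_k$. By Lemma \ref{one}(d) and independence, with probability at least $1-\exp(-c2^{k/2})$ some site $s$ of level $k$ satisfies
\[
H(\tilde\ell^{\,s0^{t_{k+1}}})\in Y_{k+1}.
\]
Lemma \ref{discs}(c) gives a net in $\cD_k$ with at most $e^{Ck}$ elements. If $k_0$ is large, then $\sum_{k\ge k_0}e^{Ck}\exp(-c2^{k/2})<1$. So we can fix parameters that work for all discs in all these nets.

The word $s0^{t_{k+1}}$ has length at most $4t_k$, and $t_{k+1}\le2t_k$. By Lemma \ref{discs}(a) and the choice of $r$, every disc of $\cD_k$ is then taken into $\cD_{k+1}$ by one of these words.

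Choose $Y$ so large that $Y_{k_0}$ must be $\lambda^{t_{k_0}}$-dense in $N_0$. Then $\ell^{0^{t_{k_0}}}\in\cD_{k_0}$ for every admissible $\ell$. Choose $k_1$ so large that all discs of $\cD_{k_1}$ are good through words in $0,\dots,3$. This is possible by the compactness of $Y$ and Lemma \ref{discs}(b). Every admissible disc is now good for the smooth map $G_v$.
\end{proof}

\begin{corollary}\label{reach}
Suppose that $G$ satisfies Proposition \ref{cover}. Let $\ell$ be admissible in $V_0$ and let $b\in W^u(N_0)$. There are orbits of $G^q$ from $\ell$ to points arbitrarily near $b$. They consist of a segment with itinerary in $0,\dots,4$, followed by a segment arbitrarily close to a piece of the backward orbit of $b$.
\end{corollary}

\begin{proof}
Some backward iterate of $b$ under $G^q$ lies near the center of a plaque $\ell_x$, $x\in N_0$. Apply the proposition to $\ell^{0^t}$, with $t$ large, and to a small neighborhood of $x$. By the inclination lemma, the resulting iterate of $\ell$ contains a disc arbitrarily close to $\ell_x$.
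\end{proof}

\section{Symplectic blenders}\label{s4}

\subsection{Blending domains}

\begin{definition}\label{blend}
A relatively compact open set $O\subset X$ meeting $\Gamma_G$ is a \emph{blending domain} for $G$ if there are $\eps,\beta>0$, an integer $T$ such that $G^{-T}$ at least halves strong unstable distances, and a continuous field $E$ of $d$-planes near the $2\eps$-plaques through $\overline O\cap\Gamma_G$, with the following property.

For every $z\in\overline O\cap\Gamma_G$ there is $y\in W^{uu}_\eps(z)\cap\Gamma_G$ such that:
\begin{itemize}
\item[(B1)] $G^T(y)\in O$;
\item[(B2)] at each point of $G^{-T}\bigl(\overline{W^{uu}_{2\eps}(G^Ty)}\bigr)$, the map $DG^T$ sends the cone of aperture $\beta$ about $E$ into the cone of aperture $\beta/2$, and at least doubles the lengths of its vectors.
\end{itemize}
\end{definition}

\begin{lemma}\label{robust}
Let $O$ be a blending domain for $G\in\cN^1_\omega$. There are hyperbolic periodic points $P_1,\dots,P_l\in\Gamma_G$ with the following property. For every $G'$ that is $C^1$ close to $G$ and every $z\in O\cap\Gamma_{G'}$, the closed plaque of radius $2\eps$ at $z$ meets the closure of $\bigcup_iW^s(P_i)\cap\Gamma_{G'}$. Here the $P_i$ are replaced by their continuations.
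\end{lemma}

\begin{proof}
Let $\Delta$ be the closure of the set of points of $\Gamma_G$ that appear in (B2). Let $\Theta$ be the maximal $G^T$-invariant subset of $\Delta$. The cones give a dominated splitting $E^-\oplus E^+$ over $\Theta$, in which $E^+$ has dimension $d$ and is expanded. Thus $E^+$ is Lagrangian. The bundle $E^-$ is dual to it through $\omega$, and so is contracted. Hence $\Theta$ is hyperbolic.

By shadowing, the chain recurrent set $\Theta_0$ of $G^T|_\Theta$ is approximated by periodic orbits which stay near $\Theta$. They lie in $\Gamma_G$ and have stable manifolds of uniform size. Choose finitely many of their points $P_i$ so that each point of $\Theta_0$ is very close to one of them.

By compactness and the continuity of holonomies, (B1) persists for $G'$ near $G$. We obtain inductively $z_0=z$, points $y_j\in W^{uu}_\eps(z_j)\cap\Gamma_{G'}$, and $z_{j+1}=G'^T(y_j)\in O$. The point $y=\lim G'^{-jT}(z_j)$ belongs to $\Gamma_{G'}$ and to the closed $2\eps$-plaque at $z$. Its forward $G'^T$-orbit stays near $\Delta$, where (B2) holds with slightly weaker constants. Its $\omega$-limit set is internally chain transitive, so it lies near $\Theta_0$ when $G'$ is near $G$.

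Take an arbitrarily small $d$-disc through $y$, tangent to the cones. Its iterates contain discs of uniform size, centered on the orbit of $y$ and tangent to the cones. One of them meets some $W^s_{loc}(P_i)$. The lemma follows from (S).
\end{proof}

\subsection{Two estimates for planes}
Below, planes and linear maps at nearby points are compared in charts.

\begin{lemma}\label{linear}
To each linear symplectic map $A$ one can assign, measurably, a Lagrangian plane $F(A)$ with the following property. Let $E,E'$ be $d$-planes and let $A'$ be linear, with
\[
\angle(E,F(A))\ge\gamma,\qquad\sigma:=\dist(E,E')+\|A-A'\|\le c\gamma.
\]
Then $|A'w|\ge c\gamma|w|$ for $w\in E'$, and $\dist(A'E',AE)\le C\gamma^{-2}\sigma$.
\end{lemma}

\begin{proof}
The symplectic singular value decomposition gives a Lagrangian $F$ such that $A$ expands no vector of $F$, contracts no vector of $F^\perp$, and has $AF\perp AF^\perp$. A unit vector $w\in E'$ has a component of length at least $c\gamma$ in $F^\perp$, which gives the first claim. Write $w=w_1+w_2$ with $w_1\in E$ and $w_2\in F$. Then $|w_2|\le C\sigma/\gamma$, so $A'w$ is within $C\sigma/\gamma$ of $AE$.
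\end{proof}

Let $P\in N_0$ be a hyperbolic fixed point of $g$. Extend the tangent planes of $W^s_{loc}(P)$ and $W^u_{loc}(P)$ to smooth Lagrangian plane fields $E_-$ and $E_+$ near $P$. We use the inclination lemma in the following exponential form, increasing $\lambda<1$ if necessary.
\begin{itemize}
\item[(I)] Suppose that an orbit segment of length $m$ stays near $P$, and a $d$-plane at its initial point makes an angle at least $\gamma\ge C\lambda^m$ with $E_-$. Then $Dg^m$ expands this plane by at least $c\gamma\lambda^{-m}$, and takes it within $C\lambda^m/\gamma$ of $E_+$.
\end{itemize}
To see this, decompose vectors along the pull-back of the final $E_-$ and the push-forward of the initial $E_+$. The first is contracted and starts exponentially close to $E_-$. The second is expanded and ends exponentially close to $E_+$.

\subsection{Creation of a blender}

\begin{proposition}\label{create}
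Let $G\in\cN^\infty_\omega$, and let $P\in\Gamma_G$ be a hyperbolic periodic point. There are smooth symplectic maps, arbitrarily $C^\infty$ close to $G$, with a blending domain containing the continuation of $P$.
\end{proposition}

\begin{proof}
Build the horseshoe so that $P\in N_0$ and $g(P)=P$, with $\eps_0$ small compared with the neighborhood in (I). After a small perturbation we may assume that $G^{-1}$ satisfies Proposition \ref{cover}. We will perturb finitely many sites with markers $5,6,7$. Let $B_\delta$ be the ball of radius $\delta$ about $P$ in $N_0$.

\medskip\noindent\emph{Step 1. Constants.}
The integer $K$ will be chosen last. Put
\[
\delta^{2n}=2^{-K(K+1)/2}.
\]
A quantity is \emph{exponentially small} if it is $O(e^{-cK^2})$. We make the following choices in order. They involve only $n,L,\mu,\chi,\lambda,\theta$.
\begin{itemize}
\item An integer $a$ such that $\bigl((\chi/\mu)^{aK^2}\chi^{K^2}\bigr)^\theta=o(\delta)$.
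\item $m=\lfloor\kappa K^2\rfloor$, with $\kappa>0$ so small that $L^m\delta\le\delta^{1/2}$. We put $\rho=\delta^{1/4}+\mu^{-m/2}$ and $\beta=\lambda^{m/2}$.
\item $m_1=\lfloor\kappa_1K^2\rfloor$, with $\kappa_1>0$ so small that $L^{m_1}\rho\to0$.
\item Any $r$ so large that $\bigl(L^{(a+2)K^2}(L\mu^{-r})^{m_1}\bigr)^\theta=o(\delta)$.
\end{itemize}
Next take any small $\eta$. Put $\gamma=e^{-\kappa_2K}$, where $\kappa_2>0$ will be fixed in Step 7. The blending domain will be the ball $O$ of radius $\rho$ about $P$ in $X$.

\medskip\noindent\emph{Step 2. Connecting words.}
We claim that there are a finite set $\cE$ of words of equal length and $c_0>0$, both independent of $K$, with the following properties. Each word consists of the site $70$ followed by symbols in $0,\dots,4$. For large $K$ and every admissible $\ell$ in $V_0$, some $e\in\cE$ satisfies
\begin{equation}\label{first}
\PP\bigl(H(\ell^e)\in B_\delta\bigr)\ge c_0\delta^{2n}.
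\end{equation}

Apply Proposition \ref{cover} for $G^{-1}$ to the disc $W^{ss}_\eps(P)$. It shows that every point of $N_0$ is a limit of points of $W^{ss}(P)$ whose forward itineraries use only $0,\dots,4$ and end in $0^\infty$. By continuity of strong stable leaves, the same holds for every point of $W(0^\infty)$. Pulling back once, every point of $W(70^\infty)$ is a limit of points $z_e\in W(e0^\infty)\cap W^{ss}(P)$, with $e$ of the required form.

By compactness and (H2), finitely many such points have the following property. For each $\ell$, one of the $z_e$ lies in the inner half of the ball on which Lemma \ref{one}(a), for the word $e$, bounds the density from below. We have $\pi g^{|e|}(z_e)=P$. By Lemma \ref{vol}, the preimage of $B_\delta$ has volume at least $c\delta^{2n}$ near $z_e$. This proves \eqref{first}. Appending zeros makes the lengths equal.

\medskip\noindent\emph{Step 3. The trials.}
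Put $J=K^3$ and $I=(a+1)K+1$. Choose distinct sites $T_{j,i}$, for $1\le j\le J$ and $1\le i\le I$, with marker $5$ and a common level $l=O(\log K)$. Thus $\alpha_l\ge K^{-C}$. Let $\Omega_j$ be the set of words
\[
\xi=\zeta_j\;T_{j,aK+1}U_1\,T_{j,aK+2}U_2\cdots T_{j,aK+K}U_K\;T_{j,I}\,e,
\]
where
\[
\zeta_j=T_{j,1}0^K\,T_{j,2}0^K\cdots T_{j,aK}0^K,
\]
each $U_k$ is any site with marker $6$ and level $k$, and $e\in\cE$. There are $\#\cE\cdot\delta^{-2n}$ words in $\Omega_j$. All have the same length $\tau$, and for large $K$
\[
|\zeta_j|\ge aK^2,\qquad\tau-|\zeta_j|\le K^2,\qquad\tau\le(a+2)K^2.
\]
No perturbed site occurs twice in one word. The parameters of the sites with markers $6$ and $7$ are \emph{shared}. Those of the sites $T_{j,i}$ belong to the $j$-th trial only.

\medskip\noindent\emph{Step 4. Returning near $P$.}
We use a second moment argument, in the spirit of the transversality method \cite{PeS}. Fix all parameters with marker $5$. Let $Z$ be the number of $\xi\in\Omega_j$ with $H(\ell_P^{\,\xi})\in B_\delta$. Conditioning on all parameters except that of $70$, and using \eqref{first}, we get $\EE Z\ge c_0$.

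By Lemma \ref{one}(b) for the site $70$, each word is counted with probability at most $C\delta^{2n}$. Suppose that $\xi$ and $\xi'$ first differ in the choice of $U_k$. Then the site $U'_k$ of $\xi'$ does not occur in $\xi$. By Lemma \ref{one}(b) for this site, both words are counted with probability at most $e^{Ck}\delta^{4n}$. For a given $\xi$ there are at most $\#\cE\cdot2^{-k(k-1)/2}\delta^{-2n}$ such words $\xi'$. Pairs which differ at most in $e$ contribute a bounded amount. Hence
\[
\EE Z^2\le C+C\sum_{k\ge1}e^{Ck}2^{-k(k-1)/2}\le C.
\]
By the Cauchy--Schwarz inequality, $\PP(Z>0)\ge c_1>0$, independently of $K$ and $j$.

Now regard the shared parameters as given. Let $q_j$ be the probability that $Z>0$ when the parameter of $T_{j,1}$ is uniform in the reduced ball, and the other parameters of the $j$-th trial have their usual law. The mean of $q_j$ over the shared parameters is at least $c_1$. \emph{We fix the shared parameters so that $\sum_jq_j\ge c_1J$.}

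Let $\cD$ be the family of discs of the form $\ell^{0^{m_1}}$ whose image under $H$ is within $\rho^{\theta/2}$ of $P$. We claim that every $\ell_0\in\cD$ satisfies
\begin{equation}\label{hit}
\PP\bigl(H(\ell_0^{\,\xi})\in B_{2\delta}\text{ for some }\xi\in\Omega_j\bigr)\ge cq_j.
\end{equation}

Freeze all parameters except that of $T_{j,1}$. Consider two admissible discs in $V_5$ through the same point $z\in W(\zeta_j0^\infty)$. For $\xi\in\Omega_j$, both meet $W(\xi0^\infty)$ within $C\mu^{-|\zeta_j|}$ of $z$. Follow these two intersection points to the end of $\xi$, and project them by $\pi$. By (H3) and the choice of $a$, the results are less than $\delta$ apart.

Let $\mathcal Z$ be the set of $z$ such that \emph{some} admissible disc through $z$ lands in $B_\delta$ for some $\xi\in\Omega_j$. Then \emph{every} admissible disc through a point of $\mathcal Z$ lands in $B_{2\delta}$ for some $\xi\in\Omega_j$. By Lemma \ref{discs}(b), $D(\ell_0,\ell_P)$ is exponentially small, and so is less than $c_*\alpha_l$. Lemma \ref{one}(d), applied to the event $z\in\mathcal Z$, now gives \eqref{hit}.

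\medskip\noindent\emph{Step 5. General position.}
Let $\ell_0\in\cD$, $\xi\in\Omega_j$ and $y_0=z(\ell_0,\xi)$. Let $1=t_1<\dots<t_I$ be the starting positions of the sites $T_{j,i}$ in $\xi$. For large $K$ we have $t_{i+1}-t_i\le2K$ and $\tau-t_I\le K$. Put
\[
E_i=Dg_v^{t_i}(y_0)E_+(y_0).
\]
For $i<I$ put
\[
A_i=Dg_v^{\,t_{i+1}-t_i}(g_v^{t_i}y_0),\qquad F_i=F(A_i).
\]
When $H(\ell_0^{\,\xi})\in B_{2\delta}$, let $F_I$ be the pull-back of $E_-(g_v^\tau y_0)$ to time $t_I$. We call $\xi$ \emph{successful} for $\ell_0$ if
\[
H(\ell_0^{\,\xi})\in B_{2\delta}\qquad\text{and}\qquad\angle(E_i,F_i)\ge\gamma\quad\text{for }1\le i\le I.
\]

Freeze all parameters except that of $T_{j,i}$. In the notation of Lemma \ref{one}, we then have $E_i=BE(y)$ and $F_i=F(z)$ for fixed Lagrangian fields $E$ and $F$. By part (c) of that lemma, the probability that $\xi$ lands in $B_{2\delta}$ and violates the $i$-th angle condition is at most $K^C\gamma^c\delta^{2n}$. The sum over $i$ and $\xi\in\Omega_j$ is at most $K^{C}\gamma^c$, which tends to zero. By \eqref{hit}, the set $\Omega_j$ contains a successful word with probability at least $cq_j-o(1)$.

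These events are independent for different $j$. Hence the probability that $\ell_0$ has no successful word is at most $e^{-cK^3}$.

\medskip\noindent\emph{Step 6. All plaques, and property (B1).}
Lemma \ref{discs}(c) gives a net in $\cD$ with at most $e^{CK^2}$ elements. For large $K$ we can therefore fix the remaining parameters so that each disc of the net has a successful word. The map $G_v$ is smooth and $O(\eta)$-close to $G$ in $C^r$. We verify Definition \ref{blend} with $T=q(\tau+m)$ and $E=E_+$.

Let $z\in\overline O\cap\Gamma_{G_v}$. Its last $m_1$ backward iterates are within $L^{m_1}\rho$ of $P$, and $H(\ell_z)$ is within $C\rho^\theta$ of $P$. So $\ell_z\in\cD$. Take a nearest disc $\ell_0$ of the net and a successful word $\xi$ for it. Put $y=z(\ell_z,\xi)$. The orbit of $y$ stays in $V$, so $y\in\Gamma_{G_v}$.

By the choice of $r$, the orbits of $y$ and $y_0$ are within $\delta$ of each other up to time $\tau$, and $H(\ell_z^{\,\xi})\in B_{3\delta}$. Thus
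\[
\dist(g_v^{\tau+m}y,P)\le C(L^m\delta+\mu^{-m})<\rho,
\]
which is (B1).

\medskip\noindent\emph{Step 7. Property (B2).}
Let $y'$ be a point as in (B2). Up to time $\tau$, its orbit is within $\delta+C\mu^{-m}$ of the orbit of $y_0$. The derivatives along the two orbits, over any time interval of length at most $2K$ in $[0,\tau]$, therefore differ by at most
\[
\sigma=e^{CK}(\delta+\mu^{-m}).
\]
This is exponentially small.

Let $E'$ be a $d$-plane at $y'$ within $\beta$ of $E_+(y')$. Let $\sigma_i$ be the distance from $Dg_v^{t_i}(y')E'$ to $E_i$. Then $\sigma_1\le C(\beta+\sigma)$. As long as $\sigma_i+\sigma\le c\gamma$, Lemma \ref{linear} gives
\[
\sigma_{i+1}\le C\gamma^{-2}(\sigma_i+\sigma).
\]
Moreover, lengths in the iterated plane are multiplied by at least $c\gamma$ between the times $t_i$ and $t_{i+1}$. We have
\[
(C\gamma^{-2})^I=\exp\bigl(2\kappa_2(a+1)K^2+O(K)\bigr).
\]
So if $\kappa_2$ is small, all the $\sigma_i$ are exponentially small, by induction.

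The last angle condition now shows that at time $\tau$ the iterated plane makes an angle at least $e^{-O(K)}$ with $E_-$. During the remaining $m$ iterates the orbit of $y'$ stays near $P$. By (I), the final plane is within $\lambda^me^{O(K)}<\beta/2$ of $E_+$. The total expansion on $E'$ is at least
\[
(c\gamma)^I\,e^{-O(K)}\lambda^{-m}.
\]
This exceeds $2$ when $\kappa_2$ is small and $K$ is large. Every vector in the cone lies in such a plane $E'$, so (B2) holds.
\end{proof}

\section{Proof of main theorems}\label{s5}

\subsection{Periodic points and connections}

\begin{lemma}\label{connect}
Let $G\in\cN^\infty_\omega$. Each of the following can be achieved by an arbitrarily $C^\infty$ small symplectic perturbation.
\begin{enumerate}
\item[(a)] Given hyperbolic periodic points $Q,Q'\in\Gamma_G$ and an open set $U$ meeting $\Gamma_G$, the manifolds $W^u(Q)$ and $W^s(Q')$ meet transversally at a point of $U\cap\Gamma_G$.
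\item[(b)] $\Gamma_G$ contains a hyperbolic periodic point.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix a periodic point $p\in\Lambda$. Since $\Lambda$ is mixing, $\Gamma_G$ contains points
\[
x\in W^{uu}(Q)\cap W^s(N_p),\qquad x'\in W^{ss}(Q')\cap W^u(N_p).
\]
Choose $b\in U\cap\Gamma_G$ over a homoclinic point of $p$ which is not on the base orbits of $x$ and $x'$. Build a horseshoe at $p$ whose orbits stay away from $b$, with $q$ a multiple of the periods of $Q$ and $Q'$. After a small perturbation, $G$ and $G^{-1}$ both satisfy Proposition \ref{cover}.

The iterates under $G^q$ of a small disc about $x$ in $W^{uu}(Q)$ contain admissible discs. By Corollary \ref{reach}, there are points $b^-\in W^{uu}(Q)$ arbitrarily near $b$ whose backward orbits stay in $V$ and do not return to a fixed small ball about $b$. Likewise there are points $b^+\in W^{ss}(Q')$, with the same property for forward orbits. Compose $G$ with a Hamiltonian diffeomorphism, supported in this ball and close to the identity, which takes $b^-$ to $b^+$ and makes the two invariant manifolds transverse there.

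(b) Take a homoclinic point $b$ and a horseshoe as above. Apply Corollary \ref{reach} to an iterate of an arbitrarily small strong unstable disc through $b$. We obtain orbit segments with both ends arbitrarily near $b$, which avoid the fixed ball in between. Closing one of them gives a periodic point $Q\in\Gamma_G$.

The rest is the classical local argument of Zehnder \cite{Z1} and Newhouse \cite{Ne}. Fix $r$. After a perturbation, the eigenvalues of modulus one at $Q$ are simple, non-real and non-resonant. If there are none, we are done. Otherwise take a local center manifold $\mathcal C$ of class $C^k$, with $k\gg r$. It is symplectic, and we take Darboux coordinates in which it is a coordinate subspace.

In Birkhoff coordinates, the return map on $\mathcal C$ differs by $O(|z|^{r+3})$ from an integrable map $(A,\vartheta)\mapsto(A,\vartheta+\nabla h(A))$. Cutting off a generating function of the difference in a small ball gives a $C^r$ small perturbation that keeps $\mathcal C$ invariant and removes the difference near $Q$. Adding a small quadratic form to $h$ makes $\nabla h$ a local diffeomorphism. So there are periodic points $Q'$, on tori with all actions positive, arbitrarily near $Q$.

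The derivative of the return map at $Q'$ is hyperbolic on the symplectic complement of $T\mathcal C$. On $T\mathcal C$ it is block triangular, with identity blocks on the diagonal. Compose with a local perturbation fixing $Q'$, whose derivative is $(\dot A,\dot\vartheta)\mapsto(t\dot A,\dot\vartheta/t)$ on $T\mathcal C$ and the identity on the complement. For $t\neq1$ near $1$, the point $Q'$ becomes hyperbolic. Its orbit lies in $V$, and it persists when the map is approximated by a smooth symplectic one.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Let $\cU$ be the $C^1$ interior of the set of $G\in\cN$ satisfying (1). We first prove density. Start from any smooth symplectic map in $\cN$. By successive $C^\infty$ small perturbations we arrange the following properties, each of which persists under $C^1$ small perturbations.

\begin{enumerate}
\item[(i)] There is a hyperbolic periodic point $P\in\Gamma_G$. This is Lemma \ref{connect}(b).
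\item[(ii)] The conclusion of Lemma \ref{robust} holds for an open set $O\ni P$ and points $P_1,\dots,P_l$. This is Proposition \ref{create}. Let $\mathcal Q$ be the union of the orbits of the $P_i$.
\item[(iii)] For each $Q\in\mathcal Q$, the manifolds $W^u(Q)$ and $W^s(P)$ meet transversally at a point of $\Gamma_G$. This is Lemma \ref{connect}(a).
\item[(iv)] For each $z\in\Gamma_G$, some point of $W^{uu}(z)\cap\Gamma_G$ has a forward iterate in $O$.
\end{enumerate}
For (iv), take a horseshoe with $P\in N_0$. Each strong unstable leaf meets $W^s(N_0)$ at a point of $\Gamma_G$, so some iterate of it contains an admissible disc in $V_0$. Now use Proposition \ref{cover}. By compactness and the continuity of holonomies, (iv) is $C^1$ open, and both the time and the distance along the leaf are bounded. We also arrange the analogues of (ii)--(iv) for $G^{-1}$, with the same $P$.

Let $G$ be any diffeomorphism with these properties. The closure $\Sigma$ of $\bigcup_{Q\in\mathcal Q}W^s(Q)\cap\Gamma_G$ is invariant. By (ii) and (iv), there is $R$ such that $W^{uu}_R(z)$ meets $\Sigma$ for every $z\in\Gamma_G$. Apply this to $G^t(z)$, pull back, and let $t\to\infty$. We get $z\in\Sigma$, so $\Sigma=\Gamma_G$.

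By (iii), the inclination lemma and (S), the closure of $W^s(P)\cap\Gamma_G$ contains each $W^s(Q)\cap\Gamma_G$. It is therefore $\Gamma_G$. The same argument applies to $W^u(P)$. This proves that $\cU$ is dense in $\cN^\infty_\omega$, and hence in every $\cN^r_\omega$.

Next we show that (1) implies (2). Let $U,U'$ be non-empty open subsets of $\Gamma_G$. Let $k$ be the period of $P$, and fix $0\le i<k$. Take $z\in U\cap W^s(P)$ and $z'\in U'\cap W^u(G^iP)$, lying on leaves $N_x$ and $N_{x'}$. Since $T_zW^s(P)\supset E^s$, there is a small disc through $z$, inside $W^u_{loc}(N_x)$, transverse to $W^s(P)$. Similarly there is a small disc through $z'$, inside $W^s_{loc}(N_{x'})$, transverse to $W^u(G^iP)$.

By the inclination lemma, for every large $t\equiv i\pmod k$ there is an orbit segment of length $t$ from the first disc to the second, which stays near the orbits of $z$ and $z'$. The full orbit stays in $V$, so it lies in $\Gamma_G$. Hence $G^t(U)\cap U'\ne\varnothing$ for all large $t$.

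Finally, consider an open set of maps on which $P$ persists. Apply Lemma \ref{connect}(a), with $Q=Q'=P$, to a countable basis of open sets $U$. It shows that generically the transverse homoclinic points of $P$ are dense in $\Gamma_G$. A set which is locally residual on an open dense set is residual, so the last assertion follows.\qed

\subsection{Proof of Theorem \ref{C}}
By Proposition \ref{erg}, it suffices to prove that $\rho=\rho_{G,\nu}$ is mixing whenever the maps $S_s$ of some horseshoe generate an ergodic group. We use that $\nu$ has full support and is locally equivalent to a product of measures on local stable and unstable sets.

Let $\psi\in L^2(\rho)$, and let $u$ be a weak accumulation point of $\psi\circ G^t$ as $t\to\infty$. By Coud\`ene's form of the Hopf argument \cite{C}, there is a set of full measure on which $u$ takes equal values at any two forward asymptotic points, and at any two backward asymptotic points. Put $u_x=u|_{N_x}$. By Lemma \ref{vol}, on a set of full $\nu$-measure the family $(u_x)$ is invariant under stable and unstable holonomies.

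As in \cite{AV}, this family has a version which is weakly continuous in $x$. Indeed, in a product box fix a typical point $x_0$. Transport $u_{x_0}$ to each point of the box, first by unstable and then by stable holonomy. Transport it also in the opposite order. Both families are weakly continuous, and by the product structure both agree with $(u_x)$ almost everywhere. So they coincide, and are invariant under both kinds of local holonomy. A continuous version is unique. Applying the same argument to the functions $u\circ G^t$ shows that it is invariant under all holonomies.

In particular, $u_p$ is invariant under the maps $S_s$, and so it is constant. Since $W^s(p)$ is dense in $\Lambda$, every $u_x$ equals this constant. Thus $u=\int\psi\,d\rho$, and $\rho$ is mixing.\qed

\section{Some remarks and open problems}\label{s6}

\subsection{The hypotheses}
Corollary \ref{B} fails if $N$ is disconnected. It also fails for large $r$ if $\Lambda$ is a point, because of invariant circles when $N$ is a surface. The example $f_2=\mathrm{id}$ shows that ``open and dense'' cannot be replaced by ``all''.

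Theorem \ref{A} answers \cite[Problem 6.1]{NP} for normally hyperbolic manifolds which are leaves of a fibered family, with an open and dense set in place of a residual one. We do not treat non-compact leaves, or homoclinic channels lying over only a part of the manifold.

\subsection{Stable ergodicity}
A blender selects suitable orbits and says nothing about $\rho_{G,\nu}$-typical ones. So the proof of Theorem \ref{A} does not make Theorem \ref{C} robust.

\begin{problem}
For $r\ge2$, is $\rho_{G,\nu}$ ergodic for an open and dense set of $G\in\cN^r_\omega$?
\end{problem}

\subsection{Homoclinic classes}
The density of $W^s(P)$ and $W^u(P)$ is robust, but we obtained the density of their transverse intersections only generically.

\begin{problem}
Is $\Gamma_G$ contained in a homoclinic class for an open and dense set of $G\in\cN^r_\omega$?
\end{problem}

\end{document}
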